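\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{problem}{Problem}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\II}{\mathrm{II}}

\begin{document}
\title[Positive Paneitz operator in large dimension]{The topology of positive
Yamabe invariant and Paneitz operator in large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every sufficiently large dimension, we construct a conformal class with
positive Yamabe invariant and positive Paneitz operator on each manifold
obtained from the sphere by surgeries of codimension at least three, and on
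each spin manifold whose fundamental class vanishes in the connective real
$K$-homology of its fundamental group. A simply connected manifold of such a
dimension has such a class if and only if it has a metric of positive scalar
curvature.
\end{abstract}

\maketitle

\section{Introduction\label{sec1}}

Let $(M,g)$ be a closed Riemannian manifold of dimension $n\geq 5$, with
scalar curvature $R$ and Ricci tensor $Rc$. Put
\begin{equation}
J=\frac{R}{2(n-1)},\quad A=\frac{Rc-Jg}{n-2},\quad
Q=-\Delta J-2|A|^{2}+\frac{n}{2}J^{2}.  \label{eq1.1}
\end{equation}
The Paneitz operator $P$ is the self-adjoint operator with quadratic form
\begin{equation}
E(\varphi)=\int_{M}\Big((\Delta\varphi)^{2}-4A(\nabla\varphi,\nabla\varphi)
+(n-2)J|\nabla\varphi|^{2}+\frac{n-4}{2}Q\varphi^{2}\Big)d\mu .  \label{eq1.2}
\end{equation}
The Yamabe invariant $Y(M,g)$ is positive exactly when the conformal class
$[g]$ contains a metric of positive scalar curvature. The fourth order
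counterpart of this fact is
\begin{equation}
Y(M,g)>0,\ P>0\ \Longleftrightarrow\ \text{some }\widetilde g\in[g]
\text{ has }\widetilde R>0\text{ and }\widetilde Q>0.  \label{eq1.3}
\end{equation}
The implication from right to left is due to Xu--Yang \cite{XY} and
Gursky--Malchiodi \cite{GM}. The converse was proved by Gursky, Hang and Lin
\cite{GHL} for $n\geq6$, and recently by Li \cite{Li} for $n=5$ (see also
\cite{H}). In a class satisfying (\ref{eq1.3}) the Green's function of $P$ is
positive, and there is a metric with $R>0$ and $Q=1$ (see \cite{GM,HY}). These
results do not say where such classes can be found. This leads to

\begin{problem}
\label{problem1.1}Which closed manifolds carry a conformal class satisfying
(\ref{eq1.3})? Does the condition $P>0$ restrict the topology of a manifold of
positive scalar curvature any further?
\end{problem}

For scalar curvature the basic tool is the theorem of Gromov--Lawson \cite{GL}
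and Schoen--Yau \cite{SY} that positivity survives surgeries of codimension at
least three. It led to the classification of \cite{GL,S1}: a simply connected
manifold of dimension at least five has positive scalar curvature if and only
if it is not spin or its $\alpha$ invariant vanishes. A spin manifold with
fundamental group $\pi$ has a fundamental class $[M]_{ko}\in ko_{n}(B\pi)$ in
connective real $K$-homology, and by work of Stolz, Jung and F\"uhring it has
positive scalar curvature when this class is zero (see \cite{S2,RS,F}). For the
Paneitz operator and $Q$ curvature, connected sums were studied in
\cite{XY,Ra,Lin}. The related condition $R>0$, $\sigma_{2}(A)>0$ survives
surgeries of codimension at least five \cite{BL}. Our main result reaches
codimension three.

\begin{theorem}
\label{thm1.1}There is an absolute constant $n_{0}$ such that a closed
connected manifold $M$ of dimension $n\geq n_{0}$ carries a metric with $R>0$
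and $Q>0$ in each of the following cases.

\begin{enumerate}
\item $M$ bounds a compact manifold $W$ with $(W,M)$ $2$-connected. This
includes every manifold obtained from $S^{n}$ by surgeries of codimension at
least three.

\item $M$ is spin and $[M]_{ko}=0$ in $ko_{n}(B\pi_{1}(M))$.

\item $M$ is simply connected and not spin.
\end{enumerate}
\end{theorem}

In (1) and (2) the fundamental group is arbitrary. Together with (\ref{eq1.3}),
the existence theorem of \cite{GM} and the Lichnerowicz--Hitchin obstruction,
the theorem gives

\begin{corollary}
\label{cor1.1}For a closed simply connected manifold $M$ of dimension
$n\geq n_{0}$ the following are equivalent.

\begin{enumerate}
\item $M$ has a metric with $R>0$.

\item $M$ has a metric with $Y(M,g)>0$ and $P>0$.

\item $M$ has a metric with $R>0$ and $Q=1$.

\item $M$ is not spin, or $M$ is spin and $\alpha(M)=0$.
\end{enumerate}
\end{corollary}

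By Rosenberg's theorem \cite{Ro}, positive scalar curvature forces $[M]_{ko}$
to lie in the kernel of the index map
$ko_{n}(B\pi)\rightarrow KO_{n}(C_{r}^{\ast}\pi)$. Hence we also have

\begin{corollary}
\label{cor1.2}Let $M$ be a closed connected spin manifold of dimension
$n\geq n_{0}$ with fundamental group $\pi$. If
$ko_{n}(B\pi)\rightarrow KO_{n}(C_{r}^{\ast}\pi)$ is injective, then statements
(1), (2) and (3) of Corollary \ref{cor1.1} are equivalent for $M$.
\end{corollary}

The hypothesis holds for free abelian groups, and for fundamental groups of
closed nonpositively curved manifolds of dimension at most $n$ (see \cite{RS}).

The Gromov--Lawson neck cannot be adapted to prove Theorem \ref{thm1.1}. In
codimension three its model is the product of $\R^{n-3}$ with a three
dimensional Euclidean end on which $J=o(r^{-2})$. But $J>0$ and $Q\geq0$ give
$-\Delta J+\frac{n}{2}J^{2}\geq0$, and comparison with the subsolution
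$r^{-3/2}$ gives $J\geq cr^{-3/2}$ on such an end. So we cannot rely on necks
which are arbitrarily thin compared with their surroundings.

Instead we use the fact that for large $n$ the operator $P$ resembles the square
of a second order operator. This gives a pointwise criterion for $P>0$, in which
$|Rc|^{2}$ may be as large as a small multiple of $nR\min R$ (Section
\ref{sec2}). We then cut out of a null bordism a neighborhood of a whole
skeleton of codimension three, in one step, and show that its boundary satisfies
the criterion. The skeleton has strata of every codimension up to $n+1$, and we
cannot afford to lose a constant at each of them. The main point of the paper
is a local model, given by three equations in Euclidean space, in which all
strata beyond a fixed codimension are treated at once (Section \ref{sec3}). It
is transplanted to a bordism in Section \ref{sec4}. In Section \ref{sec5} we
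recover $M$ from the new boundary by surgeries of codimension at least four,
which are handled by an elementary argument in the Appendix.

The constant $n_{0}$ given by the proof is very large, and we have not tried to
optimize it. We do not know whether Theorem \ref{thm1.1} holds for all $n\geq5$,
nor whether it extends to all manifolds of positive scalar curvature.

\section{A pinching condition\label{sec2}}

Throughout, norms of tensors are Hilbert--Schmidt norms. We call a closed
manifold \emph{positive} if it carries a metric with $R>0$ and $Q>0$. It may be
disconnected or empty.

\begin{lemma}
\label{lem2.1}Let $(M,g)$ be closed of dimension $n\geq13$. If there is a smooth
function $\omega>0$ with
\begin{equation}
R\geq\omega,\quad|\nabla\omega|^{2}\leq\frac{1}{5}\omega^{3},\quad
|Rc|^{2}\leq\frac{n}{100}\omega R,  \label{eq2.1}
\end{equation}
then $P>0$, and $M$ is positive.
\end{lemma}

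\begin{proof}
Insert (\ref{eq1.1}) in (\ref{eq1.2}) and integrate the term with $\Delta J$ by
parts. The Bochner formula gives
$\int Rc(\nabla\varphi,\nabla\varphi)\leq\int(\Delta\varphi)^{2}$. The remaining
gradient term is $(2+\frac{4}{n-2})J|\nabla\varphi|^{2}\geq0$, so
\begin{equation*}
E(\varphi)\geq\int_{M}\Big(\frac{n-6}{n-2}(\Delta\varphi)^{2}
-(n-4)J\varphi\Delta\varphi+(n-4)\Big(\frac{n}{4}J^{2}-|A|^{2}\Big)\varphi^{2}
\Big)d\mu .
\end{equation*}
Let $\mathcal{L}=-\Delta+\theta R$ with
$\theta=\frac{(n-2)(n-4)}{4(n-1)(n-6)}\geq\frac{1}{4}$. The integrand equals
\begin{equation*}
\frac{n-6}{n-2}(\mathcal{L}\varphi)^{2}
-(n-4)\Big(|A|^{2}+\frac{2}{n-6}J^{2}\Big)\varphi^{2}.
\end{equation*}
We have $(n-2)^{2}|A|^{2}=|Rc|^{2}-(3n-4)J^{2}$, and
$(3n-4)(n-6)\geq2(n-2)^{2}$ for $n\geq13$. Hence
\begin{equation}
E(\varphi)\geq\frac{1}{2}\int_{M}(\mathcal{L}\varphi)^{2}d\mu
-\frac{1}{n}\int_{M}|Rc|^{2}\varphi^{2}d\mu .  \label{eq2.2}
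\end{equation}
On the other hand
\begin{equation*}
\int_{M}\omega\varphi\mathcal{L}\varphi\,d\mu\geq
\int_{M}\Big(\frac{R\omega}{4}-\frac{|\nabla\omega|^{2}}{4\omega}\Big)
\varphi^{2}d\mu\geq\frac{1}{5}\int_{M}R\omega\varphi^{2}d\mu .
\end{equation*}
Since $\omega^{2}\leq R\omega$, the Cauchy--Schwarz inequality gives
$\int(\mathcal{L}\varphi)^{2}\geq\frac{1}{25}\int R\omega\varphi^{2}$. By
(\ref{eq2.2}), $E(\varphi)\geq\frac{1}{100}\int R\omega\varphi^{2}$. Thus
$P>0$, and (\ref{eq1.3}) applies to each component.
\end{proof}

The definition of $Q$ can be rewritten as
\begin{equation*}
Q=-\Delta J+\frac{2}{(n-2)^{2}}
\Big(\frac{n^{3}-4n^{2}+16n-16}{16(n-1)^{2}}R^{2}-|Rc|^{2}\Big).
\end{equation*}
For $n\geq9$ the coefficient of $R^{2}$ in the bracket exceeds $\frac12$, so
\begin{equation}
R>0,\quad\Delta R\leq0,\quad|Rc|^{2}\leq\tfrac{1}{2}R^{2}
\quad\Longrightarrow\quad Q>0.  \label{eq2.3}
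\end{equation}
By a \emph{projective bundle} we mean the total space of a bundle over a closed
manifold, with fiber $\HP^{2}$ or $\CP^{j}$, $j\geq1$, and with structure group
acting by isometries. Choose a connection and dilate the base. The resulting
metrics converge locally to the product of the fiber with a Euclidean space. By
(\ref{eq2.3}), projective bundles of dimension at least nine are positive.

We also need the following fact, which is proved in the Appendix.

\begin{proposition}
\label{prop2.1}For $n\geq9$, a manifold obtained from a positive manifold by a
surgery of codimension at least four is positive.
\end{proposition}

\section{The local model\label{sec3}}

In $\R^{d}$ consider the set where the four largest coordinates are equal. It
has codimension three, and it is stratified by the number of coordinates which
attain the maximum. We first deal with a bounded number of strata. The argument
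is a variant of the handle attaching constructions in \cite{GL,LM}.

If $\nabla\Phi\neq0$, let $B(\Phi)$ be the restriction of
$D^{2}\Phi/|\nabla\Phi|$ to $(\nabla\Phi)^{\perp}$, extended by zero, and put
\begin{equation*}
\mathcal{H}(\Phi)=\tr B(\Phi)-\tfrac{6}{5}|B(\Phi)|.
\end{equation*}
For $x\in\R^{d}$ and $l\leq d$, let $r_{l}(x)$ be the distance in $\R^{l}$ from
the vector of the $l$ largest coordinates of $x$ to the diagonal line. The
function $r_l$ is continuous and symmetric, and two of these $l$ coordinates
differ by at most $\sqrt{2}r_{l}$. Fix a smooth nondecreasing function
$\phi\leq1$ with $\phi(t)=t$ for $t\leq\frac14$ and $\phi$ constant for
$t\geq\frac12$.

\begin{lemma}
\label{lem3.1}Let $p\geq4$ be an integer and $\varepsilon,\Lambda>0$. There are
$c>0$ and smooth nonincreasing functions $h_{4},\dots,h_{p}$ on $(0,\infty)$,
with $h_{l}(0+)=\infty$ and $h_{l}=0$ on $[\varepsilon/2,\infty)$, such that
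\begin{equation}
\Phi(x,t)=\phi(t)-\sum_{l=4}^{p}h_{l}(r_{l}(x)),\qquad
\Phi:\R^{p}\times\R\rightarrow[-\infty,1],  \label{eq3.1}
\end{equation}
has the following properties.

\begin{enumerate}
\item[(a)] On $\{\Phi>-1\}$ it is smooth, with bounded derivatives of each
order.

\item[(b)] On $\{0\leq\Phi\leq c\}$ we have $|\nabla\Phi|\geq c$ and
$\mathcal{H}(\Phi)\geq-1+c$. If moreover $t\geq\frac12$, then
$\mathcal{H}(\Phi)\geq\Lambda+c$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\phi(t)$ satisfies (a) and (b) with $c=\frac18$. We choose
$h_{p},h_{p-1},\dots$ in turn. Assume that
$\Psi=\phi-\sum_{j>l}h_{j}(r_{j})$ satisfies (a) and (b) with constant $c$, and
let $\Phi=\Psi-h(r)$ with $r=r_{l}$. In this proof $C$ depends only on $\Psi$
and $c$, and $\rho\leq\varepsilon/2$ is small depending on these and $\Lambda$.

Let $u_{1}=1+3\sup_{\{\Psi>-1\}}|\nabla\Psi|$. Take a cutoff function $\beta$
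equal to $1$ on $[0,\rho/2]$ and to $0$ on $[\rho,\infty)$, and define $h$ by
$h(\rho)=0$ and
\begin{equation*}
-h'=u=\beta(r)\big(ar^{-1/10}+br^{-1}\big),\qquad a,b>0.
\end{equation*}
On $(0,\rho/2]$ the ratio $\kappa=-ru'/u$ lies in $[\frac{1}{10},1]$. Choose
first $a$ small, then $\rho_{1}<\rho/2$ with $a\rho_{1}^{-1/10}\geq u_{1}$, and
then $b$ small. In this way $h$ is as small as we like in
$C^{2}([\rho/2,\infty))$, and for each $r\leq\rho/2$
\begin{equation}
\text{either}\quad u\geq u_{1},\qquad\text{or}\quad
\kappa\leq\tfrac19\ \text{ and }\ h\leq c/2.  \label{eq3.2}
\end{equation}

If $l<p$, then $r_{l+1}$ has a positive lower bound on $\{\Psi>-1\}$. So at a
point of this set with $r\leq\rho$, the $l$ largest coordinates are strictly
larger than the others. Near such a point $r=|z|$, where $z$ is the projection
of $x$ to the space $V$ of vectors which are supported on these $l$ indices and
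have sum zero. Since $r$ has a positive lower bound on $\{\Phi>-1\}$, (a)
follows.

Consider a point with $0\leq\Phi\leq c/2$. If $r\geq\rho/2$, then (b) holds
there with $c/2$, because $h$ is $C^{2}$ small. Assume $r\leq\rho/2$. The
segment from $x$ to $x-z$ stays in $\{\Psi>-1\}$, and by symmetry $\nabla\Psi$
is orthogonal to $V$ at $x-z$. Hence at $x$ the $V$ component of $\nabla\Psi$
has length at most $Cr$. Let $e=z/r$, and let $\Pi$ be the projection to
$V\cap e^{\perp}$, which has rank $l-2\geq2$. Then
\begin{equation*}
\nabla\Phi=\nabla\Psi+ue,\qquad
D^{2}\Phi=D^{2}\Psi+\frac{u}{r}(\Pi-\kappa\,e\otimes e).
\end{equation*}
In the second case of (\ref{eq3.2}) we have $0\leq\Psi\leq c$, so
$|\nabla\Psi|\geq c$. It follows in both cases that
$C^{-1}(1+u)\leq|\nabla\Phi|\leq C(1+u)$.

Let $T=(\nabla\Phi)^{\perp}$. The function
$\mathcal{F}(B)=\tr(B|_{T})-\frac65\big|B|_{T}\big|$ is superadditive. The
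projection $e^{T}$ of $e$ to $T$ has length at most $|\nabla\Psi|/u$, so
(\ref{eq3.2}) gives $\kappa|e^{T}|^{2}\leq\frac19$. Therefore
\begin{equation*}
\mathcal{F}(\Pi-\kappa\,e\otimes e)\geq
l-2-Cr^{2}-\frac65\sqrt{l-2}-\frac{11}{45}\geq\frac{1}{20},
\end{equation*}
and
\begin{equation*}
\mathcal{H}(\Phi)\geq\frac{\mathcal{F}(D^{2}\Psi)}{|\nabla\Phi|}
+\frac{\min\{u,1\}}{Cr}.
\end{equation*}
If $u\geq1$, the right side is at least $-C+1/(C\rho)\geq\Lambda+c$. If $u<1$,
then $0\leq\Psi\leq c$ and the first term is at least $\mathcal{H}(\Psi)-Cu$,
so $\mathcal{H}(\Phi)\geq\mathcal{H}(\Psi)$. This proves (b) with a smaller
constant.
\end{proof}

Next we treat all remaining strata together. Let $\ell=10^{4}$. We will fix a
small $\delta>0$ and then a large $m\in\mathbb{N}+\frac12$ in Lemma
\ref{lem3.2}. Both are absolute constants. Put $K=1+\delta^{-2}$. For the rest
of this section $C$ denotes constants which do not depend on $n$ or $d$.

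For $0<\sigma<\delta/2$ let $\eta$ be a smooth nondecreasing function equal to
$0$ on $(-\infty,0]$ and to $1$ on $[\sigma,\infty)$. Let $\zeta''=\eta$ with
$\zeta=0$ on $(-\infty,0]$, and put
\begin{equation*}
\psi(s)=\zeta(s)+\delta^{-2}\zeta(s-2+\delta),\qquad
\chi(s)=\zeta(s)-2\zeta(s-1)+\zeta(s-2).
\end{equation*}
Then $0\leq\psi''\leq K$, with $\psi''=K$ on $[2,\infty)$. The function $\chi$
is nondecreasing, equals $1$ on $[2+\sigma,\infty)$, and satisfies
$0\leq\chi\leq\eta$ and $|\chi''|\leq\eta$. As $\sigma\rightarrow0$, $\zeta$
tends to $\frac12s_{+}^{2}$ in $C_{loc}^{1}$, and the limit of $\chi$ satisfies
$(\chi')^{2}=2\dist(\chi,\Z)$. So, given $n$, we can fix $\sigma$ with
\begin{equation}
\big|(\chi')^{2}-2\dist(\chi,\Z)\big|\leq\frac{1}{4(n+2)}  \label{eq3.3}
\end{equation}
and
\begin{equation}
\chi(1)\geq\tfrac13,\quad\chi(2-\delta/2)\leq1-\delta^{2}/9,\quad
\psi(2+\sigma)\leq3.  \label{eq3.4}
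\end{equation}
For $x\in\R^{d}$ define
\begin{equation*}
F(x)=\sum_{i}\psi(x_{i}),\qquad G(x)=\sum_{i}\chi(x_{i}),\qquad
k(x)=\sum_{i}\eta(x_{i})\leq d.
\end{equation*}
Negative coordinates do not contribute to these sums. Write
$B_{1}=D^{2}F/|\nabla F|$.

\begin{lemma}
\label{lem3.2}For a suitable choice of $\delta$ and $m$, the following holds
whenever $d\leq n+2$, $F(x)=\ell m$ and $G(x)\leq m$.

\begin{enumerate}
\item $\max_{i}x_{i}\geq2+\delta$, $|\nabla F|^{2}\geq K\ell m$ and
$|\langle\nabla F,\nabla G\rangle|\leq\frac{1}{20}|\nabla F||\nabla G|$.

\item $\tr B_{1}\geq k/C$, $|B_{1}|^{2}\leq k+C$, $|D^{2}G|^{2}\leq k$ and
$|\nabla G|\leq C$. If $G\geq m-\frac14$, then $|\nabla G|\geq\frac12$.

\item If $G=m$, put $B_{2}=D^{2}G/|\nabla G|$ and
$\tau^{2}=(\tr B_{1})^{2}+(\tr B_{2})^{2}$. Then $\tau^{2}\geq10^{5}$ and
$|B_{1}|^{2}+|B_{2}|^{2}\leq\tau^{2}/100$.
\end{enumerate}
\end{lemma}

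\begin{proof}
We have $\psi=\chi$ on $(-\infty,1]$ and $\psi(2+\delta)<9$. With (\ref{eq3.4})
this gives $\psi\leq9\chi$ on $(-\infty,2+\delta]$. Since $F>9G$, some
coordinate exceeds $2+\delta$. Integrating $((\psi')^{2})'=2\psi''\psi'$ we get
$2K(\psi-9\chi)\leq(\psi')^{2}\leq2K\psi$ on $\R$, hence
\begin{equation*}
K\ell m\leq|\nabla F|^{2}\leq2K\ell m.
\end{equation*}
The vector $\nabla G$ is supported on the indices with $x_{i}<2+\sigma$. These
contribute at most $18Km<|\nabla F|^{2}/400$ to $|\nabla F|^{2}$. This proves
(1).

At most $3m$ coordinates exceed $1$. Thus
$k'=\sum\eta(x_{i}-2+\delta)\leq3m$. We have $\Delta F=k+\delta^{-2}k'$ and
$|D^{2}F|^{2}\leq K\Delta F$, so
\begin{equation}
(\tr B_{1})^{2}\geq\frac{\delta^{2}(\Delta F)^{2}}{4\ell m},\qquad
|B_{1}|^{2}\leq\frac{K}{\Delta F}(\tr B_{1})^{2}\leq\frac{\Delta F}{\ell m}.
\label{eq3.5}
\end{equation}
Moreover $|D^{2}G|^{2}\leq k$ and $\Delta G\geq k-6m$. By (\ref{eq3.3}),
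\begin{equation}
2\sum_{i}\dist(\chi(x_{i}),\Z)-\tfrac14\leq|\nabla G|^{2}\leq2m+\tfrac14.
\label{eq3.6}
\end{equation}
The sum in (\ref{eq3.6}) is at least $\dist(G,\Z)$, which is at least $\frac14$
when $G\geq m-\frac14$. This proves (2).

Assume $G=m$. Then $\Delta F\geq k\geq m$, and (\ref{eq3.5}) gives
$\tau^{2}\geq\delta^{2}m/(4\ell)$ and $|B_{1}|^{2}\leq K\tau^{2}/m$. For
$B_{2}$ there are three cases.

If $k\geq12m$, then $\Delta G\geq k/2$, and $|B_{2}|^{2}\leq4\tau^{2}/k
\leq\tau^2/m$.

If $k\leq12m$ and $k'\geq m/2$, then $|B_{2}|^{2}\leq48m$, while
$\tau^{2}\geq m/(16\ell\delta^{2})$ by (\ref{eq3.5}). We fix $\delta$ so small
that $|B_{2}|^{2}\leq\tau^{2}/200$ in this case.

If $k\leq12m$ and $k'\leq m/2$, then at most $m/2$ coordinates exceed
$2-\delta/2$. The others contribute at least $m/2$ to $G$, and they satisfy
$\dist(\chi,\Z)\geq\delta^{2}\chi/9$ by (\ref{eq3.4}). So (\ref{eq3.6}) gives
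$|\nabla G|^{2}\geq\delta^{2}m/10$ for large $m$, and
$|B_{2}|^{2}\leq120\delta^{-2}$.

Taking $m$ large depending on $\delta$, we get (3) in all cases.
\end{proof}

Let $\Phi$ be given by Lemma \ref{lem3.1} with $p=m-\frac12$,
$\varepsilon=\delta/4$ and a constant $\Lambda$ to be fixed. Formula
(\ref{eq3.1}) defines $\Phi$ on $\R^{d}\times\R$ for every $d$, if terms with
$l>d$ are omitted. Let $\Gamma\subset\R^{2}$ be a smooth embedded curve made of
the half lines $\{m\}\times(-\infty,1]$ and $(-\infty,m-\frac14]\times\{2\}$
and an arc in $[m-\frac14,m]\times[1,2]$ joining them. Let $\gamma$ be its
signed distance function. Our model is the set $Z_{d}\subset\R^{d}\times\R$
defined by
\begin{equation}
F(x)=\ell m,\qquad\gamma(G(x),t)=0,\qquad\Phi(x,t)=0.  \label{eq3.7}
\end{equation}

\begin{proposition}
\label{prop3.1}There are absolute constants $\Lambda$ and $n_{0}\geq100$ such
that for $n\geq n_{0}$ and $d\leq n+2$ the equations (\ref{eq3.7}) have
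independent differentials along $Z_{d}$, and the induced metric satisfies
\begin{equation}
R\geq10^{4},\qquad|Rc|^{2}\leq21nR.  \label{eq3.8}
\end{equation}
The first two equations have independent differentials along their whole common
zero set.
\end{proposition}

\begin{proof}
By Lemma \ref{lem3.2}, the gradient of $\gamma(G,t)$ has length at least
$\frac12$ where the first two equations hold. Let $B_{2}$ be the Hessian of
$\gamma(G,t)$ divided by this length. For $t\leq1$ it is, up to sign, the form
in Lemma \ref{lem3.2}(3), and always $|B_{2}|\leq2\sqrt{k}+C$. The unit normals
of the first two hypersurfaces satisfy
$|\langle\nu_{1},\nu_{2}\rangle|\leq\frac{1}{20}$.

Fix a point of $Z_{d}$ and let
$I=\{i:x_{i}>\max_{j}x_{j}-\varepsilon\}$. For $i\in I$ we have
$x_{i}>2+\sigma$, so $\chi(x_{i})=1$ and $|I|\leq p$. Near the point, $\Phi$
depends only on $t$ and the differences of the $x_{i}$ with $i\in I$. It agrees
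with the function of Lemma \ref{lem3.1}, evaluated with the other $p-|I|$
variables very negative. So that lemma applies to $B_{3}=B(\Phi)$, and
$|B_{3}|\leq C$.

Let $V$ be the space of vectors supported on $I$ with sum zero. Put
$U=V\oplus\R\partial_{t}$ if $t\leq1$, and $U=V$ if $t>1$. Then $B_{3}$ and the
third unit normal $\nu_{3}$ are supported on $U$, while $\nu_{2}\perp U$. Since
$\psi''=K$ on $[2,\infty)$, the $U$ component of $\nu_{1}$ has length at most
$K\varepsilon\sqrt{m}/|\nabla F|\leq\frac{1}{100}$. Hence the three normals are
independent, and the inverse of their Gram matrix has eigenvalues in
$[0.9,1.1]$.

Up to sign, the second fundamental form of $Z_{d}$ is
$\II=\sum B_{\alpha}|_{TZ_{d}}\,\nu^{\alpha}$, where $\nu^{\alpha}$ is the dual
basis of the normal space. Let $H=\tr\II$, and let $b_{\alpha}$ be the trace of
$B_{\alpha}$ on $TZ_{d}$. The Gauss equation gives
\begin{equation}
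R=|H|^{2}-|\II|^{2}\geq\sum_{\alpha=1}^{3}
\big(0.9\,b_{\alpha}^{2}-1.1|B_{\alpha}|^{2}\big).  \label{eq3.9}
\end{equation}
We have $|b_{\alpha}-\tr B_{\alpha}|\leq\sqrt{3}|B_{\alpha}|$. Since $B_{3}$
annihilates $\nu_{2}$ and $\nu_{3}$, we also have
$|b_{3}-\tr B_{3}|\leq1.1|B_{3}(\nu_{1},\nu_{1})|\leq0.01|B_{3}|$. Thus
$b_{3}\geq1.19|B_{3}|-1$, and $b_{3}\geq1.19|B_{3}|+\Lambda$ for $t>1$. It
follows that the third term of (\ref{eq3.9}) is at least $-6$, and at least
$0.9\Lambda^{2}$ for $t>1$.

If $t\leq1$, then $G=m$, and Lemma \ref{lem3.2}(3) gives
$b_{1}^{2}+b_{2}^{2}\geq(0.8\tau)^{2}$. So
$R\geq\frac12\tau^{2}-6\geq\frac14\tau^{2}$. If $t>1$, Lemma \ref{lem3.2}(2)
gives $R\geq k^{2}/C-C(1+k)+0.9\Lambda^{2}$, with $C$ independent of $\Lambda$.
We fix $\Lambda$ large. Then in both cases
\begin{equation*}
R\geq10^{4},\qquad R\geq k^{2}/C,\qquad|\II|^{2}\leq10k+C.
\end{equation*}
In particular $|\II|^{4}\leq CR$. The Gauss equation also gives
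$|Rc|\leq|H||\II|+|\II|^{2}$, so
\begin{equation*}
|Rc|^{2}\leq2R|\II|^{2}+4|\II|^{4}\leq(20k+C)R.
\end{equation*}
As $k\leq n+2$, (\ref{eq3.8}) holds for all large $n$.
\end{proof}

\section{Removing a set of codimension three\label{sec4}}

We allow bordisms with singularities in the sense of Baas \cite{Ba}. Let
$\Sigma_{1},\dots,\Sigma_{q}$ be projective bundles with fiber $\HP^{2}$. A
\emph{singular null bordism} of a closed manifold $N$ is a compact manifold
with corners $W$, whose boundary consists of $N$ and of faces
$\partial_{1}W,\dots,\partial_{q}W$ disjoint from $N$. For each set $S$ of
indices, $\bigcap_{a\in S}\partial_{a}W$ has a neighborhood
\begin{equation*}
W_{S}\times\prod_{a\in S}\big(\Sigma_{a}\times(-1,0]\big),
\end{equation*}
and these product structures are compatible with each other. We write $y_{a}$
for the collar coordinates. A map on $W$ is \emph{basic} if near each
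$\partial_{a}W$ it does not depend on $y_{a}$ or on the point of $\Sigma_{a}$.
The case $q=0$ is an ordinary null bordism, and it suffices for Corollary
\ref{cor1.1}.

\begin{proposition}
\label{prop4.1}Let $N$ be closed of dimension $n\geq n_{0}$, let $W$ be a
singular null bordism of $N$, and let $u:(W,N)\rightarrow(X,X')$ be a basic map
to a $2$-connected CW pair. Then there are a compact smooth manifold $W'$ with
$\partial W'=N\sqcup Z$ and a map $\varpi:W'\rightarrow W$ such that

\begin{enumerate}
\item $\varpi$ is covered by an isomorphism of stable tangent bundles, and both
are the identity on $N$;

\item $u\circ\varpi$ is homotopic relative to $N$ to a map into $X'$;

\item $Z$ is positive.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the set to be removed.} We may assume that $(X,X')$ is a
simplicial pair, and that $u$ maps an open collar $\mathcal{C}$ of $N$ into
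$X'$. Let $u_{1},\dots,u_{b}$ be the barycentric coordinates of $u$ in a finite
subcomplex containing $u(W)$, and put $\epsilon=1/(3b)$. Products of bump
functions in the interior of $W_{S}$ with cutoff functions of the $y_{a}$ give
smooth basic partitions of unity. So there are smooth basic functions $f_{i}$
with $|f_{i}-u_{i}|<\epsilon$. Let $f_{0}$ be smooth, equal to $2$ near $N$ and
to $-1$ outside a compact subset of $\mathcal{C}$. Define
\begin{equation*}
I(w)=\{i:f_{i}(w)=\max_{0\leq j\leq b}f_{j}(w)\},\qquad
\mathcal{K}=\{w:|I(w)|\geq4\}.
\end{equation*}
On $W\times\R$ put $\xi_{i}(w,s)=f_{i}(w)+s$. By Sard's theorem, after adding
small constants to $f_{1},\dots,f_{b}$, the differentials $d\xi_{i}$,
$i\in I(w)$, are independent at every $(w,s)$. In particular $|I(w)|\leq n+2$.

On $\{f_{0}<0\}\setminus\mathcal{K}$ let $f_{\ast}$ be the maximum of
$\epsilon$ and the fourth largest of $f_{1},\dots,f_{b}$ (if there is one). The
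weights $(f_{i}-f_{\ast})_{+}$ are not all zero, at most three are nonzero, and
a nonzero weight implies $u_{i}>0$. After normalization they define a point of
the $2$-skeleton $X^{(2)}$ in the smallest simplex containing $u(w)$. Move
$u(w)$ linearly towards this point, using a cutoff function which is supported
in $\{f_{0}<0\}$ and equals $1$ outside $\mathcal{C}$. Points of $\mathcal{C}$
stay in $X'$, so this deforms $u|_{W\setminus\mathcal{K}}$ into
$X'\cup X^{(2)}$. As $(X,X')$ is $2$-connected,
\begin{equation}
u|_{W\setminus\mathcal{K}}\text{ is homotopic relative to }N
\text{ to a map into }X'.  \label{eq4.1}
\end{equation}

\emph{Step 2: the ambient metric.} Give $\Sigma_{a}$ a connection metric
$g_{a}^{h}+g_{a}^{v}$, where the fiber metric $g_{a}^{v}$ has scalar curvature
$1$. Choose a metric $g$ on $W\times\R$, invariant under translation in $s$,
with two properties. First, the $d\xi_{i}$, $i\in I(w)$, are orthonormal at each
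$(w,s)$. Second, near $\partial_{a}W\times\R$ it is a product with one factor
$dy_{a}^{2}+g_{a}^{h}+g_{a}^{v}$. Such metrics exist locally, since the $f_i$
are basic and $I(w')\subset I(w)$ for $w'$ near $w$. Both properties survive
when the dual metrics are averaged by a basic partition of unity.

Extend each collar to $y_{a}<\infty$, call the result $\overline{W}$, and extend
$f_{i}$ and $g$ by the product structure. Let $\vartheta:\R\rightarrow[0,1]$ be
smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For small
$\rho>0$ and large $\lambda$ put
\begin{equation*}
\rho_{a}=\lambda^{1-\vartheta(y_{a})}\rho^{\vartheta(y_{a})},\qquad
\omega=\frac12\Big(10^{4}+\sum_{a}\rho_{a}^{-2}\Big),
\end{equation*}
with $\rho_{a}=\lambda$ outside the $a$th collar. Let $g_{\lambda}$ be obtained
from $\lambda^{2}g$ by replacing each $\lambda^{2}g_{a}^{v}$ with
$\rho_{a}^{2}g_{a}^{v}$. The derivatives of $\log\rho_{a}$ with respect to the
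arclength $\lambda y_{a}$ are $O(\lambda^{-1}\log\lambda)$. In particular
$|\nabla\omega|/\omega\rightarrow0$ uniformly as $\lambda\rightarrow\infty$.

\emph{Step 3: definition of $W'$.} Put $x_{i}=\lambda\xi_{i}$ and
$v_{a}=\lambda(y_{a}-1)$. In $\overline{W}\times\R\times\R$, with metric
$g_{\lambda}+dt^{2}$, let $W'$ be the set
\begin{equation}
F(x)=\ell m,\qquad\gamma(G(x),t)=0,\qquad
\Phi(x,t)-\sum_{a}\zeta(v_{a})\geq0,  \label{eq4.2}
\end{equation}
where $\zeta(v_a)=0$ outside the $a$th collar. Let $Z$ be the subset where
equality holds. The first equation determines $s$ as a function of $w$. The
other conditions give $0\leq t\leq2$ and an upper bound for each $v_{a}$. So
$W'$ is compact. For large $\lambda$, over a fixed neighborhood of $N$ only
$x_{0}$ is positive. There $W'$ is the slice $s=\mathrm{const}$, $t=2$, and it
does not meet $Z$.

Let $\varpi$ be the projection to $\overline{W}$, followed by the retraction
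onto $W$. Since $h_{4}(0+)=\infty$, its image misses $\mathcal{K}$. So (2)
follows from (\ref{eq4.1}). We claim that for small $\rho$ and then large
$\lambda$, the first two functions in (\ref{eq4.2}) have independent
differentials along $W'$, all three have along $Z$, and the induced metric on
$Z$ satisfies (\ref{eq2.1}). Then $W'$ is a submanifold with framed normal
bundle, which gives (1), and Lemma \ref{lem2.1} gives (3).

\emph{Step 4: proof of the claim.} Take any sequence of points of $W'$, away
from $N$, with $\lambda\rightarrow\infty$. Pass to a subsequence along which
their projections converge to some $w\in\overline{W}$, $t$ converges, and each
of $x_{i}$, $v_{a}$, $\rho_{a}$ has a finite or infinite limit. The $x_{i}$ and
$v_{a}$ are bounded above, and those which tend to $-\infty$ drop out of
(\ref{eq4.2}). The remaining indices $i$ belong to $I(w)$, so their number $d$
is at most $n+2$.

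The pointed metrics $g_{\lambda}$ converge smoothly to the product of a
Euclidean space with one copy of $\HP^{2}$, of scalar curvature
$\lim\rho_{a}^{-2}$, for each $\rho_{a}$ with finite limit. The remaining
functions $x_{i}$ and $v_{a}$ converge smoothly to orthonormal affine
coordinates on the Euclidean factor. So (\ref{eq4.2}) converges to the same
system in Euclidean space, and it suffices to check the claim there with strict
inequalities. The statement on the first two functions is in Proposition
\ref{prop3.1}. Assume now that the points lie on $Z$, and let
$\beta=\lim\sum\rho_{a}^{-2}$. The $\HP^{2}$ factors contribute $\beta$ to $R$
and at most $\beta^{2}/8$ to $|Rc|^{2}$.

If no $v_{a}$ remains, the limit of $Z$ is the product of $Z_{d}$, a Euclidean
space and these factors. By (\ref{eq3.8}) and $n\geq100$,
\begin{equation*}
R\geq2\omega,\qquad|Rc|^{2}\leq\Big(21n+\frac{\beta}{8}\Big)R
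\leq\frac{n}{200}\omega R.
\end{equation*}

If some $v_{a}$ remains, then $\beta\geq\rho^{-2}$. The gradient of
$\Phi-\sum\zeta(v_{a})$ has a positive lower bound on the limit of $Z$. Indeed,
this follows from Lemma \ref{lem3.1}(b) where $\Phi\leq c$, and elsewhere some
$\zeta(v_{a})\geq c/q$, so $\zeta'(v_{a})$ is bounded below. This gradient lies
in the span of $U$ and the $\partial_{v_{a}}$, in the notation of Proposition
\ref{prop3.1}. So the three normals are almost orthogonal as before, and the
Euclidean submanifold which they define has curvature bounded independently of
$\rho$. Thus $R=\beta+O(1)$ and $|Rc|^{2}\leq\beta^{2}/8+O(1)$. For small $\rho$
we get $R>\omega$ and $|Rc|^{2}\leq\frac{n}{200}\omega R$ again.
\end{proof}

\section{Proof of the main theorem\label{sec5}}

Let $n\geq n_{0}$. For a map $X'\rightarrow BO$ we consider manifolds with a
lift of the stable tangent bundle to $X'$. The bordism classes which contain a
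positive manifold form a subgroup. We call them positive classes. The next lemma
is the usual bordism argument (see \cite{GL,RS}), one codimension higher.

\begin{lemma}
\label{lem5.1}Let $M$ be closed and connected, with a $3$-connected lift
$M\rightarrow X'$. If its bordism class is positive, then $M$ is positive.
\end{lemma}

\begin{proof}
Let $V$ be a bordism from a positive manifold $Z$ to $M$. By removing a ball we
may assume $Z\neq\emptyset$. Surgeries in the interior on spheres of dimension
$0$ and $1$ make $V$ connected with $\pi_{1}(V)=\pi_{1}(M)$. Suppose $(V,M)$ is
$(j-1)$-connected, with $j=2$ or $3$. Then $\pi_{j}(V,M)$ is finitely generated
over the group ring. Since $M\rightarrow X'$ is $3$-connected, its generators
come from the kernel of $\pi_{j}(V)\rightarrow\pi_{j}(X')$, and can be killed by
surgery. So we may assume that $(V,M)$ is $3$-connected. By \cite{W}, $V$ is
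built from $M$ with handles of index at least four. Hence $M$ is obtained from
$Z$ by surgeries of codimension at least four, and Proposition \ref{prop2.1}
applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.1}(1)]
Apply Proposition \ref{prop4.1} with $(X,X')=(W,M)$ and $u$ the identity. We get
a bordism $W'$ from $M$ to a positive manifold, and a retraction
$W'\rightarrow M$ covered by a map of stable tangent bundles. Now use Lemma
\ref{lem5.1} with $X'=M$.
\end{proof}

For (2) we use two facts about the natural map
$D:\Omega_{n}^{Spin}(X)\rightarrow ko_{n}(X)$.

\begin{enumerate}
\item[(i)] After localization at $2$, $D$ has a right inverse which is natural
in $X$ \cite{ABP}, and its kernel is generated by projective bundles with fiber
$\HP^{2}$ \cite{S2}.

\item[(ii)] There are spin projective bundles $\Sigma_{1},\Sigma_{2},\dots$ with
fiber $\HP^{2}$ such that, after inverting $2$, $D$ factors through an
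isomorphism from spin bordism with singularities $\Sigma_{a}$ to $ko_{n}(X)$
(see \cite{KS,RS,F}). Thus if $Dz=0$, then for some $j$ every representative of
$2^{j}z$ has a singular spin null bordism with a basic map to $X$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm1.1}(2)]
Let $X'$ be the second Postnikov stage of $M$ and $X=B\pi_{1}(M)$. Using a
mapping cylinder we regard $(X,X')$ as a $2$-connected pair. The map
$M\rightarrow BSpin\times X'$ is $3$-connected. By Lemma \ref{lem5.1} it
suffices to show that the class $z\in\Omega_{n}^{Spin}(X')$ of $M$ is positive.
By assumption its image in $ko_{n}(X)$ is zero.

By (ii) and Proposition \ref{prop4.1}, $2^{j}z$ is positive for some $j$. Now
localize at $2$, let $\iota$ be the right inverse in (i), and write
\begin{equation*}
z=(z-\iota Dz)+\iota Dz.
\end{equation*}
The first term lies in $\ker D$, which is generated by projective bundles. By
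naturality the second term lies in the kernel of
$\Omega_{n}^{Spin}(X')\rightarrow\Omega_{n}^{Spin}(X)$, which consists of
positive classes by Proposition \ref{prop4.1} with $q=0$. So an odd multiple of
$z$ is positive. Hence $z$ is positive.
\end{proof}

For (3) we use the following facts, valid for $n>0$.

\begin{enumerate}
\item[(iii)] $\Omega_{n}^{SO}$ and $\Omega_{n}^{U}$ are generated by projective
bundles with complex projective fibers (see \cite{St} and the proof of Corollary
C in \cite{GL}).

\item[(iv)] The kernel of the map from $\Omega_{n}^{SO}$ to unoriented bordism
is $2\Omega_{n}^{SO}$, and it lies in the image of $\Omega_{n}^{U}$. A manifold
whose Stiefel--Whitney numbers involving $w_{1}$ or $w_{3}$ vanish is unoriented
bordant to a spin$^{c}$ manifold (see \cite{St}).

\item[(v)] After localization at $2$, the kernel of the index map
$\Omega_{n}^{Spin^{c}}\rightarrow ku_{n}$ is generated by projective bundles
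with fiber $\CP^{2}$ or $\HP^{2}$ \cite{Gr}. For even $n$, the group $ku_{n}$ is
generated by the index of $\CP^{n/2}$.
\end{enumerate}

It follows that the subgroup of $\Omega_{n}^{SO}$ generated by positive
spin$^{c}$ manifolds contains $2\Omega_{n}^{SO}$ and all spin$^{c}$ manifolds.
So it contains every oriented manifold with $w_{3}=0$.

\begin{proof}[Proof of Theorem \ref{thm1.1}(3)]
Since $M$ is simply connected and not spin, $w_{2}:\pi_{2}(M)\rightarrow\Z/2$ is
onto. Let $L$ be its kernel. The Moore--Postnikov factorization of the tangent
map gives $M\rightarrow X'\rightarrow BSO$, where the first map is $3$-connected
and the second is a principal fibration with fiber $K(L,2)$. Its classifying
class lies in $H^{3}(BSO;L)\cong L/2L$, so it has the form $W_{3}\otimes a$,
where $W_{3}$ is the integral Stiefel--Whitney class.

We claim that $M$ is oriented bordant to a positive manifold $M_{0}$ which has a
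lift to $X'$. If $a\in2L$, every oriented manifold has a lift, and we use (iii).
Otherwise some homomorphism $L\rightarrow\Z/2$ sends $a$ to $1$. As $M$ has a
lift, this gives $w_{3}(M)=0$. So we can take $M_{0}$ positive and spin$^{c}$,
and it has a lift because $W_{3}(M_{0})=0$.

Apply Proposition \ref{prop4.1} to the $2$-connected pair $(BSO,X')$, with $W$
an oriented null bordism of $M\sqcup-M_{0}$ and $u$ classifying its stable
tangent bundle. It shows that $[M]-[M_{0}]$ is a positive class over $X'$. Hence
so is $[M]$, and Lemma \ref{lem5.1} finishes the proof.
\end{proof}

\section{Appendix\label{sec6}}

We prove Proposition \ref{prop2.1}. Let $k\geq4$ be the codimension, and let
$g_{\circ}$ be the round metric on $S^{k-1}$. For $0<a<1$, the cone
\begin{equation}
g_{\R^{n-k}}+dr^{2}+a^{2}r^{2}g_{\circ}  \label{eq6.1}
\end{equation}
has
\begin{equation*}
R=\frac{(k-1)(k-2)(1-a^{2})}{a^{2}r^{2}},\quad|Rc|^{2}=\frac{R^{2}}{k-1},
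\quad\Delta R=-\frac{2(k-4)}{r^{2}}R.
\end{equation*}
By (\ref{eq2.3}) it has $Q>0$, and so does the cylinder
$\R^{n-k+1}\times S^{k-1}$.

Let $g$ have $R>0$ and $Q>0$, and let $S$ be the surgery sphere. Using an
orthonormal framing and the normal exponential map, identify a neighborhood of
$S$ with $S\times B^{k}$. Then $g$ agrees along $S$ with
$g_{0}=g_{S}+dr^{2}+r^{2}g_{\circ}$. Take a cutoff function $\beta(r)$ equal to
$1$ near $0$, and on $M\setminus S$ put
\begin{equation*}
g_{\varepsilon}=g-\varepsilon\beta(r)\big(r^{2}g_{\circ}+2r^{1/2}g_{0}\big).
\end{equation*}
Near a point with $r=\rho$ small, use normal coordinates on $S$ and dilate all
coordinates by $1/\rho$. If $g_{E}$ is the Euclidean metric, then in $C^{4}$ on
a fixed ball
\begin{equation*}
\rho^{-2}g=g_{E}+O(\rho),\qquad\rho^{-2}(g_{\varepsilon}-g)
=-\varepsilon\big(r^{2}g_{\circ}+2\rho^{1/2}r^{1/2}g_{E}+O(\rho)\big).
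\end{equation*}
The quantities $J$ and $Q$ are smooth functions of the $4$-jet of the metric.
Their variations at $g_{E}$ in the direction $-2r^{1/2}g_{E}$ are
$\Delta r^{1/2}$ and $-\Delta^{2}r^{1/2}$. Let $j_{\varepsilon}$ and
$q_{\varepsilon}$ be the values of $J$ and $Q$ at $r=1$ for (\ref{eq6.1}) with
$a^{2}=1-\varepsilon$. Both are positive, and Taylor's formula gives
\begin{align*}
\rho^{2}J_{g_{\varepsilon}}&=\rho^{2}J_{g}+j_{\varepsilon}
+\varepsilon\rho^{1/2}\big(\tfrac12(k-\tfrac32)
+O(\varepsilon+\rho^{1/2})\big),\\
\rho^{4}Q_{g_{\varepsilon}}&=\rho^{4}Q_{g}+q_{\varepsilon}
+\varepsilon\rho^{1/2}\big(\tfrac34(k-\tfrac32)(k-\tfrac72)
+O(\varepsilon+\rho^{1/2})\big).
\end{align*}
So there is $\rho_{0}>0$ such that $g_{\varepsilon}$ has $R>0$ and $Q>0$ on
$\{0<r\leq\rho_{0}\}$ for all small $\varepsilon$. On the rest of $M$ this holds
for small $\varepsilon$ by continuity. Fix such an $\varepsilon$.

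In the dilated $C^{4}$ norm, $g_{\varepsilon}$ and
$g_{S}+dr^{2}+a^{2}r^{2}g_{\circ}$ both converge to (\ref{eq6.1}) as
$\rho\rightarrow0$. Interpolating on $\{\rho\leq r\leq2\rho\}$ with $\rho$
small, we may therefore assume that near $S$ the metric is
\begin{equation}
g_{S}+f(s)^{2}(ds^{2}+g_{\circ}),\qquad(\log f)'=-\alpha(s),  \label{eq6.2}
\end{equation}
with $\alpha=a$ and $f=ar\rightarrow0$ as $s\rightarrow\infty$.

For any metric of the form (\ref{eq6.2}), $f^{2}R$ and $f^{4}Q$ are polynomials
in $\alpha,\alpha',\alpha'',\alpha'''$, up to errors $O(f^{2})$ coming from
$g_{S}$. When $\alpha$ is a constant in $[0,a]$ these polynomials are positive,
since they belong to the cones (\ref{eq6.1}) or to the cylinder. So they stay
positive for a fixed function $\alpha$ which decreases slowly enough from $a$ to
$0$. If the decrease starts at a large value of $s$, the errors are negligible.
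We get a metric with $R>0$ and $Q>0$ and with a product end
$S\times[0,\infty)\times S^{k-1}$, where the radius of $S^{k-1}$ is as small as
we wish. Finally, fix a metric on $D^{n-k+1}$ which is a product near its
boundary $(S,g_{S})$. Its product with a small round $S^{k-1}$ has $R>0$ and
$Q>0$, and gluing it to the end performs the surgery.

\end{document}
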